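\documentclass[10pt]{amsart}

\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\theoremstyle{remark}
\newtheorem*{notation}{Notation}

\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\length}{length}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}

\begin{document}

\title[The Waldhausen conjecture in all genera]{Heegaard surfaces and incompressible surfaces: the Waldhausen conjecture in all genera}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We show that all the strongly irreducible Heegaard surfaces of a closed orientable irreducible 3--manifold are obtained from finitely many of them by adding incompressible surfaces and twisting along tori. The same holds for all irreducible splittings after untelescoping. As a consequence, every closed orientable 3--manifold has only polynomially many Heegaard splittings of genus $g$, up to homeomorphism.
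\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Every closed orientable 3--manifold $M$ is a union of two handlebodies that meet in their common boundary, and a basic problem is to describe all such Heegaard splittings of $M$. Waldhausen \cite{W2} asked whether they satisfy a finiteness theorem. If the genus is fixed, there are finitely many splittings up to homeomorphism. This is due to Johannson \cite{Jo} for Haken manifolds and to Li \cite{L1} for atoroidal ones. If the genus is not fixed, finiteness fails: Casson and Gordon found manifolds with irreducible splittings of arbitrarily large genus, and Kobayashi \cite{Ko} found manifolds in which the number of such splittings grows at least as fast as a given polynomial in the genus. Moriah, Schleimer and Sedgwick \cite{MSS} noticed that the known infinite families are Haken sums $H+nK$, and proved that $K$ is incompressible whenever such a sequence contains infinitely many distinct strongly irreducible splittings. Li \cite{L2} then proved that a non-Haken manifold has only finitely many irreducible splittings altogether.

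These results do not describe the set of all splittings of a Haken manifold, which is where the infinite families occur. Our purpose is to prove a finiteness theorem that treats all genera at once. It says that, apart from twisting along tori, adding incompressible surfaces is the only source of infinitely many strongly irreducible splittings.

\begin{theorem}\label{main}
Let $M$ be a closed orientable irreducible 3--manifold. There are finitely many strongly irreducible Heegaard surfaces $H_i$, and for each $i$ a finite, possibly empty, set of closed surfaces $K_{ij}$ carried together with $H_i$ by a branched surface, such that
\begin{enumerate}
\item up to isotopy and twists along tori, every strongly irreducible Heegaard surface of $M$ is a Haken sum $H_i+\sum_j n_jK_{ij}$ with $n_j\ge 0$,
\item every component of every sum $\sum_jn_jK_{ij}$ is $\pi_1$--injective and has negative Euler characteristic.
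\end{enumerate}
If $M$ is atoroidal, the twists are not needed.
\end{theorem}

Weakly reducible splittings satisfy the same theorem once they are untelescoped, see Theorem~\ref{T2}. This gives a quantitative form of the Waldhausen conjecture for every closed orientable 3--manifold.

\begin{theorem}\label{count}
For every closed orientable 3--manifold $M$ there are constants $C$ and $d$ such that, for all $g\ge1$, $M$ has at most $Cg^d$ Heegaard splittings of genus $g$ up to homeomorphism. If $M$ is irreducible, this holds up to isotopy and twists along tori. If $M$ is also atoroidal, it holds up to isotopy.
\end{theorem}

By Kobayashi's examples, $d$ cannot be chosen independently of $M$. For strongly irreducible splittings of atoroidal manifolds, a polynomial bound can be read off from Theorem 1.3 of \cite{L1}; the weakly reducible case and the toroidal case are the new ones. We do not use Johannson's theorem, so we also obtain a new proof of it for closed manifolds. For related counts of incompressible surfaces, see Dunfield, Garoufalidis and Rubinstein \cite{DGR} and Lackenby and Tsvietkova \cite{LT}.

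If $M$ is non-Haken, then there are no surfaces $K_{ij}$, and Theorem~\ref{main} together with \cite{CG} gives the theorem of \cite{L2}. More generally, we have the following.

\begin{corollary}
If a closed orientable irreducible 3--manifold has strongly irreducible Heegaard splittings of arbitrarily large genus, then it contains an incompressible surface of genus at least two.
\end{corollary}

For non-Haken hyperbolic manifolds, Colding and Gabai \cite{CoG} made Li's theorem effective, and Colding, Gabai and Ketover \cite{CGK} showed how to list the irreducible splittings without repetition. Our results stop short of such a classification. We do not determine which of the sums in Theorem~\ref{main} are strongly irreducible Heegaard surfaces, or when two of them are isotopic.

Both theorems are deduced from the next one. A \emph{splitting system} is a closed orientable surface $S=F\sqcup P$ in $M$, where $F$ is incompressible and has no two components parallel, and $P$ consists of one strongly irreducible Heegaard surface in each component of $M$ cut along $F$ that is not a product. When $F=\emptyset$, this is a strongly irreducible Heegaard surface of $M$. Two surfaces are \emph{equivalent} if they differ by an isotopy and twists along tori.

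\begin{theorem}\label{T2}
Let $M$ be a closed orientable irreducible 3--manifold other than $S^3$, a lens space or $T^3$, and let $\mathcal S$ be a set of splitting systems closed under equivalence. There are finitely many triples $(B_i,H_i,A_i)$ such that
\begin{enumerate}
\item $B_i$ is a branched surface, $H_i\in\mathcal S$ is carried by $B_i$, and $A_i$ is either empty or a splitting of a sub-branched surface of $B_i$,
\item every connected closed surface carried by $A_i$ is $\pi_1$--injective and has negative Euler characteristic,
\item every member of $\mathcal S$ is equivalent to some $H_i+K$, where $K$ is empty or carried by $A_i$.
\end{enumerate}
\end{theorem}

Here is the plan of the proof. Splitting systems are carried by finitely many branched surfaces, and we take representatives of least area. In section~\ref{Szero} we show that a sequence $S_n$ of these cannot accumulate on a measured lamination with Euler characteristic $0$. This uses Li's description of such laminations and extends the twisting argument of section 6 of \cite{L1}, but it needs neither strong irreducibility nor atoroidality. The result is a linear isoperimetric inequality. In section~\ref{Sshort} we deduce that $S_n$ has few short essential curves that bound disks in $M$. In section~\ref{Sinc} we write $S_n=H+K_n$ and construct an incompressible branched surface carrying the $K_n$. The use of nested disks and Scharlemann's no-nesting lemma comes from \cite{MSS,L2}, and enlarging the horizontal boundary by splitting is a device of \cite{L2,CoG}. We must control every sector on which the weights are unbounded, however slowly they grow, and a new construction is needed when $S_n$ spirals along a compressing curve.

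\section{Splitting systems and branched surfaces}\label{Spre}

\begin{notation}
Until section~\ref{Sproof}, $M$ is as in Theorem~\ref{T2}. Incompressible surfaces are two-sided and have no sphere components. For a branched surface $B$, we write $N(B)$ for a fibered neighborhood, and $\partial_hN(B)$ and $\partial_vN(B)$ for its horizontal and vertical boundary. We follow \cite{L1} for other terminology on branched surfaces. A closed surface carried by $B$ is identified with its vector of weights, so that addition is the Haken sum.
\end{notation}

\subsection{Twists and disks}

A \emph{twist} along an embedded torus $T=\R^2/\Z^2$ is a homeomorphism given by $(x,t)\mapsto(x+tv,t)$ on a neighborhood $T\times[0,1]$, where $v\in\Z^2$, and by the identity elsewhere. A compressible torus in $M$ bounds a solid torus or lies in a ball, and in both cases the twists along it are isotopic to the identity. So, in an atoroidal manifold, equivalent surfaces are isotopic.

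Recall that a Heegaard surface is \emph{strongly irreducible} if each compressing disk on one side meets each compressing disk on the other. By Kneser--Haken finiteness, the number of components of a splitting system is bounded in terms of $M$.

Scharlemann's no-nesting lemma \cite[Lemma 2.2]{S} says that if a curve in a strongly irreducible Heegaard surface bounds an embedded disk transverse to the surface, then it bounds a disk in one of the two compression bodies. We need a slight extension.

\begin{lemma}\label{Lnest}
Let $c$ be an essential simple closed curve in a splitting system $S$. Suppose that $c$ bounds an embedded disk $\Delta$ in $M$, and that the framings of $c$ given by $\Delta$ and by $S$ differ by at most one. Then $c$ bounds a disk whose interior is disjoint from $S$.
\end{lemma}
\begin{proof}
Write $S=F\sqcup P$. As $F$ is $\pi_1$--injective, $c\subset P$. If the framings agree, we can make $\Delta$ transverse to $S$, also along $c$. The circles of $\Delta\cap F$ are trivial in $F$ and can be removed by exchanging disks. Now the no-nesting lemma applies.

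Suppose the framings differ by one. We can arrange that $\Delta$ is transverse to $S$ except at two points of $c$. Then $\Delta\cap S$ consists of $c$, some circles, and one arc $\alpha$ joining these two points, and the two ends of $\alpha$ leave $c$ on opposite sides in $S$. The arc $\alpha$ cuts $\Delta$ into two disks. After smoothing, each is transverse to $S$, and their boundaries have intersection number one in $S$. By the first case, both curves bound compressing disks. These lie on opposite sides, because the intersection number is odd. So a component of $P$ is stabilized. A stabilized splitting is strongly irreducible only if it is the genus one splitting of $S^3$, so this case does not occur.
\end{proof}

\subsection{Almost normal surfaces}

By \cite{JR}, $M$ has a one-vertex triangulation in which the vertex link is the only normal 2--sphere.

\begin{theorem}[Rubinstein \cite{R}, Stocking \cite{St}]\label{TRS}
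A splitting system $F\sqcup P$ can be isotoped so that $F$ is normal and each component of $P$ is normal or almost normal.
\end{theorem}

When $F\ne\emptyset$, one first normalizes $F$ and then works in the induced cell decomposition of each piece; see \cite[section 4]{La} and also \cite{BDS}.

We may assume that some type of normal triangle does not occur in the resulting surface. Indeed, if all types occur, the sheets closest to the vertex form the vertex link, possibly with a tube attached. No component of a splitting system is a sphere or a compressible torus, so there is a tube and it leads to another normal surface. An isotopy then removes the vertex link and the tube.

Identifying adjacent parallel normal disks as in \cite{FO}, we obtain a finite collection of branched surfaces that carry all splitting systems up to isotopy. For such a branched surface $B$, we call a carried surface or lamination \emph{normal} if it avoids the sectors containing almost normal pieces. Since a triangle type is missing, $B$ carries no normal sphere or projective plane. Hence every normal measured lamination carried by $B$ has $\chi\le 0$.

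We fix one such $B$ until section~\ref{Sproof}. Triangulate $B$ with the branch locus in the 1--skeleton, and make every triangle equilateral. This defines length and area in every surface carried by $B$.

\begin{definition}
A splitting system carried by $B$ is \emph{minimal} if it has weight one on each sector containing an almost normal piece, and has least area among the equivalent surfaces that are carried by $B$ in this way.
\end{definition}

Every splitting system is equivalent to one that is minimal for a branched surface in our collection.

\subsection{Gaps}

Let $X$ be a closed surface carried by $B$. The points of $X$ on an $I$--fiber of $N(B)$ are called \emph{sheets}, and the arc between two consecutive sheets is a \emph{gap}. The gaps form an $I$--bundle over a compact surface $J(X)$, which inherits a triangulation. Each gap over $\partial J(X)$ meets $\partial_vN(B)$, so the length of $\partial J(X)$ is bounded in terms of $B$. When we treat a subcomplex as a surface, we mean a small regular neighborhood of it.

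Let $Z\subset J(X)$ be a subsurface. The union of a thin neighborhood of $X$ and the gaps over $J(X)-Z$ is a fibered neighborhood of a branched surface that fully carries $X$. We say that it is obtained by \emph{splitting along $Z$}. Let $B_R(X)$ be the result of splitting along the $R$--neighborhood of $\partial J(X)$.

\begin{lemma}\label{Lgap}
The area of the $R$--neighborhood of a triangle in $J(X)$ is bounded by a polynomial in $R$ that depends only on $B$. For fixed $R$ there are finitely many possibilities for $B_R(X)$, and the weights of $X$ on $B_R(X)$ are given by one of finitely many integral linear functions of the weights of $X$ on $B$.
\end{lemma}
\begin{proof}
A triangle of $J(X)$ is determined by its image in $B$ and the number $k$ of sheets below it. When we cross an edge, $k$ changes to $\pm k$ plus a signed sum of at most two weights. So within $R$ steps there are only polynomially many values of $k$. At $\partial J(X)$, the number $k$ is itself a weight. Hence a triangle near $\partial J(X)$ is specified by a short path in $B$, and this path gives $k$ as a linear function of the weights. The branched surface $B_R(X)$ is determined by these triangles and their order on the fibers, and its weights are differences of the numbers $k$ and the weights on $B$.
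\end{proof}

\subsection{Lifts and holonomy}\label{SSlift}

Let $E$ be a connected surface with a smooth immersion $E\to B$, for instance a leaf of a carried lamination or a cover of one. A \emph{lift} of $E$ to $X$ is a map $E\to X$ that commutes with the maps to $B$. A sheet of $X$ over $x\in E$ \emph{follows $E$ for distance $\rho$} if every path of length at most $\rho$ in $E$ from $x$ lifts to a path in $X$ from that sheet. If two sheets over $x$ do so, then so do all the sheets between them.

Suppose $E$ is simply connected, and choose a transverse orientation. We can number the sheets of $X$ over each $x\in E$ by consecutive integers $a(x)+1,\dots,b(x)$, so that a sheet keeps its number for as long as it follows $E$. Indeed, $a$ changes by the weight of a sector whenever that sector joins or leaves from below, and this is consistent by the branch equations. Each difference $b(x)-a(y)$ is a linear function of the weights of $X$. If $E$ is compact, then the number of lifts of $E$ to $X$ is
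\begin{equation}\label{Elift}
\max\{0,\ \min b-\max a\}.
\end{equation}
Interpolating across the gaps, we extend the numbering to a real coordinate $u$ on the fibers.

For general $E$, we number the sheets over the universal cover. The group $\pi_1(E)$ acts on the numbers by maps $u\mapsto\pm u+\mathrm{const}$. If $E$ is transversely oriented, these are translations, and they define the \emph{holonomy} $\pi_1(E)\to\Z$ of $X$. The holonomy along a loop depends only on its transversely oriented image in $B$, and it is linear in $X$.

Two points $x\in E$ and $x'\in E'$ with the same image in $B$ \emph{diverge within distance $\rho$} if there are paths of length less than $\rho$ from $x$ and $x'$ that run together in $B$ and then take different branches at the branch locus. If the path from $x$ takes the lower branch, then every sheet that follows $E$ from $x$ for distance $\rho$ lies below every sheet that follows $E'$ from $x'$ for distance $\rho$. This is how we will know that lifts are embedded.

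\section{Laminations with Euler characteristic 0}\label{Szero}

In this section and the next two, $\{S_n\}$ is a sequence of minimal splitting systems carried by $B$. We say that $\{S_n\}$ \emph{follows} a normal lamination $\mu$ if, for each compact disk in the universal cover of a leaf of $\mu$, the number of lifts of the disk to $S_n$ tends to infinity. Our goal is to show that this does not happen when $\mu$ is measured and $\chi(\mu)=0$.

\begin{lemma}\label{Ltorus}
The sequence $\{S_n\}$ follows no normal torus or Klein bottle.
\end{lemma}
\begin{proof}
Suppose it follows $E$. If $E$ bounds a twisted $I$--bundle made of gaps, replace $E$ by the core of this bundle. Then $J(E)$ has no closed component, so there is $\rho$ such that any two points of $E$ on the same fiber diverge within distance $\rho$.

Let $T$ be $E$ if $E$ is a torus, and the orientable double cover of $E$ otherwise. Let $h_n\colon\pi_1(T)\to\Z$ be the holonomy of $S_n$. If $h_n=0$ for infinitely many $n$, then $T$ has unboundedly many lifts to $S_n$. Each covers a component of area at most $\area(T)$, which contradicts the bound on the number of components. So $h_n\ne0$ for large $n$. Let $\|h_n\|$ be the maximum of $|h_n|$ on a fixed basis.

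Identify the universal cover of $E$ with the Euclidean plane. Take a very large disk centered at the origin, and let $k$ be the number of one of its lifts to $S_n$. There is an affine function $\ell\colon\R^2\to\R$ that is equivariant for the action of $\pi_1(E)$ on the numbers. For a torus we choose it with $\ell(0)=k$. For a Klein bottle we average a $\pi_1(T)$--equivariant affine function over $\pi_1(E)/\pi_1(T)$.

The translate of the disk by $v\in\pi_1(T)$ has a lift numbered $k+h_n(v)$. For a Klein bottle, the remaining translates have lifts whose numbers are the reflections of these. The center of the reflection, and the values of $\ell$ on a fixed fundamental domain, are within a bounded multiple of $\|h_n\|$ of $\ell(0)$. Since we may pass to intermediate sheets, we conclude:
\begin{itemize}
\item[($*$)] for any $m$ and all large $n$, every integer within $m\|h_n\|$ of $\ell(x)$ is the number of a sheet that follows $E$ from $x$ for distance $\rho$.
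\end{itemize}

Take $m=5$. By ($*$) and the choice of $\rho$, the region $|u-\ell|\le4\|h_n\|$ descends to an $I$--bundle over $E$ that is embedded in $N(B)$. Let $e>0$ generate the image of $h_n$, so that $e\le\|h_n\|$. The part $1\le u-\ell\le 1+2e$ is a product $T\times[0,1]$, which $S_n$ meets in
\[
\{(x,t):\ \ell(x)+2et\in\Z\}.
\]
A twist by a vector $v$ with $h_n(v)=e$ changes this to $\{\ell(x)+et\in\Z\}$. The new surface is carried by $B$ and has weights $S_n-eT$. This contradicts minimality.
\end{proof}

We use two facts about measured laminations. First, a measured lamination carried by $B$ is a finite disjoint union of families of compact leaves and exceptional minimal laminations \cite[Theorem I.3.2]{MSh}. The second is the following.

\begin{theorem}[Lemma 4.5 of \cite{L1}]\label{TLi}
Let $\mu$ be an exceptional minimal measured lamination with $\chi(\mu)=0$ in a closed orientable irreducible 3--manifold other than $T^3$. Suppose $\mu$ is fully carried by a branched surface that carries no sphere. After splitting and passing to sub-branched surfaces, $\mu$ is fully carried by a branched surface whose branch locus has no double point and whose sectors are annuli and M\"obius bands.
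\end{theorem}

As in \cite{L1}, we construct a measured lamination from its weights by splitting open the singular leaves only. If it is exceptional minimal, then any two of its points on the same fiber diverge, because between them lies a complementary interval that leads to $\partial_vN(B)$.

\begin{lemma}\label{Llam}
The sequence $\{S_n\}$ follows no normal exceptional minimal measured lamination with Euler characteristic $0$.
\end{lemma}
\begin{proof}
Suppose it follows $\mu$, and let $B'$ be given by Theorem~\ref{TLi}, with $\mu\subset N(B')\subset N(B)$. Then $N(B')$ has a Seifert fibration by circles transverse to the $I$--fibers. The base $Q$ is a neighborhood of a train track, with a cone point for each M\"obius band. The $I$--fibers project to the ties of $Q$, and the preimage of a tie that misses the cone points is a \emph{vertical annulus}. We may assume $\partial_hN(B')\subset\mu$, so the components of $\partial_hN(B')$ are annuli. Choose $\rho_0$ so that any two points of $\partial_hN(B')$ on the same fiber of $N(B)$ diverge within distance $\rho_0$.

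Suppose we slide each component $G$ of $\partial_hN(B')$ along the fibers of $N(B)$ to a new position $G'$, each point of which lies on or between sheets of $S_n$ that follow the corresponding leaf for distance $\rho_0$. By section~\ref{SSlift}, the order of points on each fiber is unchanged. So this motion extends to a fiber-preserving embedding of $N(B')$ in $N(B)$. We denote its image by $Y_n$. We will change $S_n$ only inside $Y_n$, which does not affect the almost normal pieces.

Since $B'$ is connected, the holonomy of $S_n$ along a regular circle fiber is independent of the fiber up to sign. Let $h_n$ be its absolute value. After passing to a subsequence, there are two cases.

\smallskip
\emph{Case 1: $h_n=0$ for all $n$.}

Each $G$ has a lift to $S_n$ whose points follow the leaf for a distance $\rho_n$, where $\rho_n\to\infty$. Take these lifts as the surfaces $G'$, and enlarge $Y_n$ slightly so that its horizontal boundary misses $S_n$. Then $S_n$ meets each vertical annulus in circles. After reparametrizing the $I$--fibers, $S_n\cap Y_n$ is the preimage of a 1--manifold $\alpha_n\subset Q$ transverse to the ties. It misses the cone points, as $S_n$ is orientable. We define the area of a component of $\alpha_n$ to be the area of its preimage. This depends only on its route in the train track.

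The largest area of a component of $\alpha_n$ tends to infinity. To see this, take an arbitrarily long annulus $E$, made of circle fibers, in a leaf of $\mu$ disjoint from $\partial_hN(B')$. Distinct points of $E\cup\partial_hN(B')$ on the same fiber diverge within a fixed distance. For large $n$, $E$ has a lift to $S_n$ that follows its leaf for this distance. This lift is embedded and lies in $Y_n$.

Group together the components of $\alpha_n$ that are parallel along the ties. Each region between non-parallel neighbors contains a cusp, a cone point or a one-sided curve of $Q$, so the number of groups is bounded. Let $\beta_n$ consist of one component from each group, with the components labeled.

Dehn twists generate a subgroup of finite index in the mapping class group of $Q$ relative to its boundary and cone points. This is the theorem of Dehn and Lickorish; see \cite{Li,Stu} for the non-orientable case. So, after passing to a subsequence, any two of the labeled 1--manifolds $\beta_n$ differ by a product of Dehn twists and an isotopy that keeps the endpoints in their vertical sides of $Q$. We may also assume that the area of each labeled component is non-decreasing in $n$.

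For large $n$, such a product of twists takes $\alpha_n$ to a union of parallel copies of the components of $\beta_1$, with the same endpoints and with smaller total area. A Dehn twist of $Q$ lifts to a twist along a torus in $Y_n$. Hence $S_n$ is equivalent to a surface of smaller area carried by $B$, a contradiction.

\smallskip
\emph{Case 2: $h_n>0$ for all $n$.}

There are no M\"obius band sectors, since the square of a one-sided loop has zero holonomy. For each $G$, choose a map $G\to\R/\Z$ that restricts to a diffeomorphism on each circle fiber, and let $\theta$ be its lift to the universal cover. Choose its sign so that $h_n\theta$ is equivariant for the holonomy. The argument for ($*$) shows that, for any $m$ and all large $n$, there is a constant $k$ such that all sheets numbered within $mh_n$ of $k+h_n\theta$ follow the leaf for distance $\rho_0$. Let $G'$ be the surface $u=k+h_n\theta$.

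Now $S_n$ crosses each circle fiber of $G'$ in $h_n$ points, always in the same direction. So it meets each vertical annulus of $Y_n$ in $h_n$ parallel spirals from the bottom to the top. They make at least $m-1$ turns, because the top and the bottom diverge within distance $\rho_0$.

Fix a torus $T$ carried by $B'$; it may be taken to be a union of circle fibers. A twist along $T$ in the direction of these fibers preserves each vertical annulus, and acts on it by one Dehn twist for each circle of intersection with $T$. The handedness of the spirals is the sign of the holonomy along the fibers, and this is constant on the transversely oriented torus $T$. So, for one choice of direction, all these Dehn twists unwind the spirals.

Take $m$ much larger than the weights of $T$. After the twist, the arcs in each vertical annulus are isotopic rel boundary to spirals with fewer turns, transverse to the $I$--fibers. We straighten them first over the switches, fixing $\partial_vN(B')$, and then over the branches. This is possible because the components of the diffeomorphism group of an annulus rel boundary are contractible. We obtain a surface equivalent to $S_n$ with weights $S_n-h_nT$, a contradiction.
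\end{proof}

Let $X_n$ be closed surfaces carried by $B$ such that the vectors $S_n-X_n$ are bounded. By Lemma~\ref{Lgap} and a diagonal argument, we can pass to a subsequence such that, for each $R$, the branched surface $B_R=B_R(X_n)$ and the linear functions giving its weights are independent of $n$ for large $n$. We can also arrange that each weight of $X_n$ on $B_R$ is eventually constant or tends to infinity. In the latter case we call the sector \emph{heavy}.

\begin{proposition}\label{Pneg}
There is $R_0$ such that every nonzero non-negative solution of the branch equations of $B_{R_0}$ supported on the heavy sectors has negative Euler characteristic.
\end{proposition}
\begin{proof}
The solutions supported on the heavy sectors of $B_R$ give a closed cone of normal solutions for $B$, and these cones decrease with $R$. If the proposition fails, their intersection contains a nonzero solution with $\chi\ge0$. Since normal measured laminations have $\chi\le0$, the corresponding lamination contains a torus, a Klein bottle, or an exceptional minimal lamination with $\chi=0$. Call it $\mu$.

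Let $E$ be a compact disk in the universal cover of a leaf of $\mu$. It is parallel to a disk in a non-singular leaf, so for every $R$ the map $E\to B$ factors through the heavy sectors of $B_R$. Take $R$ larger than the diameter of $E$. No gap of $X_n$ inside $N(B_R)$ is within distance $R$ of $\partial J(X_n)$. Hence a path of length less than $R$ in $B$ that lifts at one sheet in a fiber of $N(B_R)$ lifts at all the sheets in that fiber. A sufficiently short piece of a path in $E$ lifts at some such sheet, because $B_R$ fully carries $X_n$. Working backwards along the path, we see that the whole path lifts at every sheet in the initial fiber.

Thus the number of lifts of $E$ to $X_n$ is at least the weight of a heavy sector, and tends to infinity. By \eqref{Elift}, the number of lifts to $S_n$ differs from it by a bounded amount. So $\{S_n\}$ follows $\mu$, which contradicts Lemma~\ref{Ltorus} or Lemma~\ref{Llam}.
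\end{proof}

\begin{corollary}\label{Ciso}
For this subsequence there is a constant $C$ such that every compact surface $E$ that is a union of triangles in $X_n$ or in $J(X_n)$ satisfies
\[
\area(E)\le C\bigl(\max\{0,-\chi(E)\}+\length(\partial E)+1\bigr).
\]
\end{corollary}
\begin{proof}
If $E\subset J(X_n)$, replace it by the horizontal boundary of the $I$--bundle over it. This is a double cover of $E$, and it covers each triangle of $X_n$ at most twice. Suppose the ratio of the two sides is unbounded along surfaces $E_j$. Count the triangles of $E_j$ over each triangle of $B_{R_0}$ and divide by $\area(E_j)$. The counts satisfy the branch equations, and compute $\chi(E_j)$, up to errors bounded by a multiple of $\length(\partial E_j)$. So a subsequence converges to a nonzero non-negative solution with $\chi\ge 0$, supported on the heavy sectors. This contradicts Proposition~\ref{Pneg}.
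\end{proof}

\section{Short curves that bound disks}\label{Sshort}

We pass to a subsequence for which Corollary~\ref{Ciso} holds with $X_n=S_n$. Let us call a simple closed curve in $S_n$ \emph{unknotted} if it bounds an embedded disk in $M$ whose framing differs from that of $S_n$ by at most one.

\begin{lemma}\label{Lshort}
Let $\gamma$ be a piecewise linear closed curve in $B$. There are numbers $N$ and $\rho$ such that, for every $n$, all but at most $N$ of the unknotted lifts of $\gamma$ to $S_n$ bound disks of diameter at most $\rho$ in $S_n$.
\end{lemma}
\begin{proof}
After a subdivision, which only changes the constant in Corollary~\ref{Ciso}, $\gamma$ is an edge path. In this proof, ``bounded'' means bounded independently of $n$. If a lift of $\gamma$ bounds a disk in $S_n$, then the disk has bounded area, and hence bounded diameter. So we only need to bound the number of unknotted lifts $c$ that are essential in $S_n$.

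Call a triangle of $S_n$ \emph{exposed} if it is outermost on its fibers or borders a gap whose triangle meets $\partial J(S_n)$. The number of exposed triangles is bounded. A lift is determined by its initial sheet, so it is enough to show that $c$ passes within a bounded distance of an exposed triangle. We may assume that $c$ meets none.

By Lemma~\ref{Lnest}, $c$ bounds a disk $D$ with interior disjoint from $S_n$. A collar of $c$ in $D$ lies in the $I$--bundle of gaps over a component $J$ of $J(S_n)$. Make $D$ transverse to the vertical boundary of this bundle, and cut $D$ along the circles of intersection. The piece containing $c$ is a planar surface in the bundle, whose other boundary circles lie over $\partial J$. Hence the image of $c$ is null-homotopic in the closed surface obtained by capping off $J$ with disks.

The horizontal boundary of the bundle, capped off with disks, covers this closed surface, and so $c$ bounds a disk in it. Thus $c$ cuts off a planar surface $E\subset S_n$ whose other boundary circles lie over $\partial J$. Both $\length(\partial E)$ and $|\chi(E)|$ are bounded, so $E$ has bounded area by Corollary~\ref{Ciso}. Since $c$ is essential, $E$ has a second boundary circle, and therefore contains an exposed triangle.
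\end{proof}

\section{An incompressible branched surface}\label{Sinc}

We will use the following two results.

\begin{theorem}[Floyd--Oertel \cite{FO}, Oertel {\cite[Theorem 2]{O}}]\label{TFO}
Let $A$ be a branched surface in a closed orientable irreducible 3--manifold that fully carries a closed surface and carries no sphere or torus. Suppose that $A$ has no disk of contact and no monogon, and that $\partial_hN(A)$ is incompressible in the complement of the interior of $N(A)$. Then every connected closed surface carried by $A$ is $\pi_1$--injective.
\end{theorem}

The hypothesis in \cite{O} is that $A$ has no Reeb component, which holds when $A$ carries no torus.

\begin{lemma}[Lemma 4.1 of \cite{L1}]\label{Ldoc}
Let $A$ fully carry a closed surface $X$. If $\partial_hN(A)$ has no disk component and no disk of contact is disjoint from $X$, then $A$ has no disk of contact.
\end{lemma}

The goal of this section is to prove the next proposition.

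\begin{proposition}\label{Pmain}
Let $\{S_n\}$ be a sequence of distinct minimal splitting systems carried by $B$. There are a term $H$ of the sequence and a splitting $A$ of a sub-branched surface of $B$ such that
\begin{enumerate}
\item every connected closed surface carried by $A$ is $\pi_1$--injective and has negative Euler characteristic,
\item $S_n-H$ is carried by $A$ for infinitely many $n$.
\end{enumerate}
\end{proposition}

We begin by choosing $H$. Pass to a subsequence whose weight vectors span an affine space of the least possible dimension, let $H$ be its first term, and put $K_n=S_n-H$. An integral linear function that is constant on infinitely many $S_n$ is then constant on all of them. So:
\begin{itemize}
\item[($**$)] for every integral linear function $\lambda$, either $\lambda(K_n)=0$ for all $n$ or $|\lambda(K_n)|\to\infty$.
\end{itemize}
In particular, for large $n$, $K_n$ is a nonempty normal surface carried by $B$. We keep $H$ fixed and pass to further subsequences, so that Lemma~\ref{Lshort} holds and so that Proposition~\ref{Pneg} and Corollary~\ref{Ciso} hold for $X_n=K_n$. Write $B_R=B_R(K_n)$ and $J_n=J(K_n)$.

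The weights of $K_n$ on $B_R$ are positive and are given by linear functions. By ($**$), every sector of every $B_R$ is heavy. Hence every closed surface carried by $B_{R_0}$ has negative Euler characteristic.

Let $\widehat K_n$ be the boundary of a thin neighborhood of $K_n$. If we split along $Z\subset J_n$, the horizontal boundary of the result is a subsurface of $\widehat K_n$. The rest of $\widehat K_n$ is a double cover of $J_n-Z$.

\begin{lemma}\label{Llarge}
After passing to a subsequence, there is a splitting $A$ of $B_{R_0}$ that fully carries each $K_n$, such that
\begin{enumerate}
\item $B_R$ is a splitting of $A$ for large $R$,
\item every component of $\partial_hN(A)$ has genus at least two and is $\pi_1$--injective in $\widehat K_n$,
\item $A$ has no disk of contact.
\end{enumerate}
\end{lemma}
\begin{proof}
We may assume that the circles of $\partial J_n$ do not depend on $n$, and that for each such circle $\delta$ the area of the component of $J_n$ containing $\delta$ is constant or tends to infinity. In the first case, let $U_\delta$ be this whole component.

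In the second case, let $U(R)$ be the $R$--neighborhood of $\delta$. By Lemma~\ref{Lgap}, its area grows at most polynomially. So, given $\epsilon>0$, for large $n$ there is $R\ge R_0$, bounded independently of $n$, with
\[
\length(\partial U(R))+1\le\epsilon\cdot\area(U(R)).
\]
Put $U_\delta=U(R)$. If $\epsilon$ is small, Corollary~\ref{Ciso} shows that $-\chi(U_\delta)$ is much larger than the number of boundary circles of $U_\delta$. Hence each component of $\widehat K_n$ over $U_\delta$ has genus at least two.

Let $Z$ be the union of the surfaces $U_\delta$ and of all disk components of their complement in $J_n$. By Corollary~\ref{Ciso}, these disks have bounded area. So $Z$ lies within a bounded distance of $\partial J_n$, and for a subsequence the result $A$ of splitting along $Z$ is independent of $n$. This gives (1).

A closed component of $\partial_hN(A)$ is orientable and carried by $B_{R_0}$, so it has genus at least two. Any other component contains a surface over some $U_\delta$ of the second kind. Thus all components have genus at least two. No component of $J_n-Z$ is a disk, and so no component of $\widehat K_n-\partial_hN(A)$ is a disk. This gives (2). A disk of contact disjoint from $K_n$ would cover a component of $J_n-Z$ with boundary, which would then be a disk. So (3) follows from Lemma~\ref{Ldoc}.
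\end{proof}

\begin{lemma}\label{Linc}
The surface $\partial_hN(A)$ is incompressible in the complement of the interior of $N(A)$.
\end{lemma}
\begin{proof}
Suppose $D$ is a compressing disk, with boundary $c$ in a component $G$ of $\partial_hN(A)$. Let $h\in H^1(G;\Z)$ be the holonomy of $H$, and orient $c$ so that $p=h(c)\ge0$. We first choose a loop $\gamma$ that is nontrivial in $\pi_1(G)$.

If $p=0$, let $\gamma=c$. Suppose $p>0$. Some component of $G$ cut along $c$ has positive genus. Let $e_0$ be a non-separating curve in it. Dragging a boundary circle that comes from $c$ around a curve dual to $e_0$, we get simple closed curves in all the classes $e_0+jc$. So there is a simple loop $e$ in $G$ with $q=h(e)>p$ that touches $c$ from one side at a single point $x$. Let $\gamma=cec^{-1}e^{-1}$, based at $x$. Essential simple loops in $G$ that commute are equal or inverse in $\pi_1(G)$. Since $q>p$, the loop $\gamma$ is nontrivial.

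Let $N$ and $\rho$ be given by Lemma~\ref{Lshort} for the image of $\gamma$ in $B$. Choose $R$ so large that a component $G^+$ of $\partial_hN(B_R)$ contains the $(\rho+1)$--neighborhood of $G$ in $\widehat K_n$. All weights of $K_n$ on $B_R$ tend to infinity. So there is a collar $G^+\times[0,m_n+1]$ of $G^+$ in $N(B_R)$ that meets $K_n$ in the levels $1,\dots,m_n$, where $m_n\to\infty$. The disk $D$ meets this collar only in $c\times\{0\}$.

We make $H$ transverse to $G^+$ and the collar thin, so that $H$ crosses it in a product. The Haken sum $S_n=H+K_n$ cuts the levels along $H$ and joins each level to the next. Thus, apart from a bounded number of levels at the top and the bottom, $S_n$ meets the collar in a staircase, which we may write as
\[
\{(y,u):\ u\equiv\phi(y)\ \mathrm{mod}\ 1\}
\]
for a map $\phi\colon G^+\to\R/\Z$. The restriction of $\phi$ to $G$ represents $h$, because $K_n$ has zero holonomy on $G$. Since $h(\gamma)=0$, the loop $\gamma$ has a closed lift starting at each level of the staircase that is not close to the top or the bottom. We claim that these lifts are unknotted simple closed curves.

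If $p=0$, a lift is a core circle of the annulus $c\times[0,m_n+1]$. It bounds a subdisk of
\[
\Pi=D\cup\bigl(c\times[0,m_n+1]\bigr),
\]
and this subdisk is transverse to $S_n$ along its boundary.

Suppose $p>0$. The lift starting at $(x,u)$ consists of two lifts of $c$, from height $u$ to $u+p$ and from $u+q$ to $u+q+p$, and two lifts of $e$, from $u$ to $u+q$ and from $u+p$ to $u+q+p$. These four heights are distinct, so the lift is simple. Close up the two lifts of $c$ by the vertical arcs
\[
\{x\}\times[u,u+p]\quad\text{and}\quad\{x\}\times[u+q,u+q+p].
\]
As $q>p$, this gives two disjoint circles, which bound nested disks in $\Pi$. Push the interior of the larger disk slightly off $\Pi$, to the side away from $e$. Join the two disks by the vertical rectangle between the two lifts of $e$. The result is an embedded disk $\Delta$ bounded by our lift.

Along the lower lift of $e$, the disk $\Delta$ leaves $S_n$ upwards, and along the other three arcs it leaves downwards. It passes from one side of $S_n$ to the other only twice, by a half turn at each end of the lower lift of $e$. So the framings given by $\Delta$ and $S_n$ differ by at most one. This proves the claim.

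For large $n$, more than $N$ of these lifts start in the middle third of the collar. By Lemma~\ref{Lshort}, one of them bounds a disk of diameter at most $\rho$ in $S_n$. This disk lies in the staircase, and its projection to $G^+$ is a null-homotopy of $\gamma$ in $\widehat K_n$. This contradicts part 2 of Lemma~\ref{Llarge}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{Pmain}]
Every surface carried by $A$ has negative Euler characteristic. By Theorem~\ref{TFO} and Lemmas \ref{Llarge} and \ref{Linc}, it remains to exclude monogons. Given a monogon, join two parallel copies of it by a band that runs the long way around the annulus of $\partial_vN(A)$ that it meets. This gives a disk whose boundary cuts off a pair of pants from a component of $\partial_hN(A)$. That component has positive genus, so the disk is a compressing disk, which contradicts Lemma~\ref{Linc}.
\end{proof}

\section{Proofs of the main theorems}\label{Sproof}

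\begin{proof}[Proof of Theorem~\ref{T2}]
It suffices to treat each branched surface $B$ of the finite collection in section~\ref{Spre}. Let $\mathcal S_B$ be the set of members of $\mathcal S$ that are minimal for $B$. Consider the sets of weight vectors
\[
\{H+K:\ K\text{ is empty or carried by }A\},
\]
where $H\in\mathcal S_B$ and $A$ satisfies (1) and (2) of the theorem. Each is a translate of a finitely generated monoid of integer vectors. So there are only countably many such sets, say $\mathcal E_1,\mathcal E_2,\dots$. They cover $\mathcal S_B$, since $A$ may be empty.

If no finite number of them covers $\mathcal S_B$, we can choose distinct $S_n\in\mathcal S_B$ with $S_n\notin\mathcal E_1\cup\dots\cup\mathcal E_n$. By Proposition~\ref{Pmain}, some $\mathcal E_j$ contains infinitely many of the $S_n$, a contradiction.
\end{proof}

The manifolds $S^3$ and $S^2\times S^1$, the lens spaces and $T^3$ have at most one Heegaard surface of each genus up to isotopy, and all of these are stabilizations of a single one \cite{W1,BnO,BoO}. So Theorems \ref{main} and \ref{count} hold for them.

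\begin{proof}[Proof of Theorem~\ref{main}]
Apply Theorem~\ref{T2} to the set of strongly irreducible Heegaard surfaces. Let the $K_{ij}$ be a finite set of generators for the monoid of non-negative integer solutions of the branch equations of $A_i$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{count}]
Suppose first that $M$ is as in Theorem~\ref{T2}, and apply that theorem to the set of all splitting systems. Each system is equivalent to some $H_i+\sum_jn_jK_{ij}$, where $\chi(K_{ij})\le-1$. Euler characteristic is additive, so the number of equivalence classes of systems $S$ with $-\chi(S)\le t$ is bounded by a polynomial in $t$.

Consider an irreducible Heegaard splitting of genus $g$. By Scharlemann and Thompson \cite{ST2}, it is the amalgamation of a generalized Heegaard splitting in which the thin surfaces are incompressible and the thick surfaces are strongly irreducible, and each of these surfaces has genus at most $g$. The generalized splitting determines its amalgamation up to isotopy. See section 3 of \cite{La} for these facts.

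By \cite{ST1}, an irreducible Heegaard surface of a product is either a level surface or two level surfaces joined by a vertical tube. We delete each thick surface of the first kind, together with an adjacent thin surface. Then the thick surfaces of the product pieces are determined. Summing over all the compression bodies $V$, we have
\[
\sum_V\bigl(\chi(\partial_-V)-\chi(\partial_+V)\bigr)=4g-4 .
\]
Each term is non-negative, and each product piece contributes at least $2$. So there are at most $2g-2$ product pieces.

Keep one thin surface from each parallel family, and keep the thick surfaces of the pieces that are not products. This is a splitting system $S$. It has at most $N$ components, where $N$ depends only on $M$, and $-\chi(S)\le 2Ng$. The generalized splitting is recovered from $S$, the sizes of the parallel families, and a transverse orientation of one surface, which determines those of the others. For a given $S$ there are at most $2(2g)^N$ such choices. Hence the number of equivalence classes of irreducible splittings of genus $g$ is bounded by a polynomial in $g$.

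In an irreducible manifold, every Heegaard splitting is obtained from an irreducible one by stabilizing some number of times \cite{W1}, and stabilization is unique up to isotopy. Summing over the genera up to $g$ proves the theorem for irreducible $M$. If $M$ is atoroidal, equivalence is isotopy.

Finally, let $M$ be any closed orientable 3--manifold. By Haken's lemma \cite{Ha}, a splitting of genus $g$ is a connected sum of splittings of the prime summands, each of genus at most $g$. The homeomorphism type of the sum is determined by the summands, with their sides ordered, up to orientation-preserving homeomorphism. Twists preserve orientation, so the product of the bounds for the prime summands gives a polynomial bound for $M$.
\end{proof}

\end{document}
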